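# Artin's conjecture for noncommutative surfaces with a smooth curve at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Artin's conjecture on the birational classification of noncommutative surfaces for every surface on which a normal element cuts out the twisted homogeneous coordinate ring of a smooth curve. The main case is that of elliptic algebras. We show that an elliptic algebra is either a cone, or has degree at most 9 and is birational to a Sklyanin algebra. In degrees 2 to 7, every elliptic algebra other than a cone is a blowup of a Sklyanin algebra. The surface is not assumed to be smooth, and the parameters are not assumed to be generic.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic zero.

Smith [Sm] proved that the graded modules over the Weyl algebra are the quasi-coherent sheaves on a stacky curve. He closed by asking why so noncommutative an algebra should be governed by commutative geometry, and suggested that the reason is its Gelfand–Kirillov (GK) dimension. The general form of this expectation is the central open problem about noncommutative surfaces. For a graded Ore domain $R$, write $D(R)$ for the degree-zero part of its graded quotient ring.

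**Artin's conjecture** [Ar1]. *If $R$ is a connected graded noetherian domain of GK dimension 3, then $D(R)$ is one of the following:*

1. *finite-dimensional over its centre;*
2. *the quotient ring of an Ore extension of the function field of a curve;*
3. *$D(S)$ for a three-dimensional Sklyanin algebra $S$.*

### Results

Let $C$ be a smooth connected projective curve with function field $K$. Let $\sigma\in\operatorname{Aut}C$, and let $\mathfrak d$ be a divisor of degree $d>0$. Define $\mathfrak d_n$ for $n\in\mathbb Z$ by $\mathfrak d_1=\mathfrak d$ and $\mathfrak d_{m+n}=\mathfrak d_m+\sigma^{m*}\mathfrak d_n$. The *twisted homogeneous coordinate ring* is
$$B=B(C,\mathfrak d,\sigma)=\bigoplus_n H^0(C,\mathcal O(\mathfrak d_n))\,z^n\subset K[z^{\pm1};\sigma],\qquad zf=f^\sigma z,$$
where $f^\sigma=f\circ\sigma$.

A *filtered deformation* of $B$ is an $\mathbb N$-filtered algebra $A=\bigcup A_n$ with $\operatorname{gr}A=B$. Its Rees algebra $T=\bigoplus A_nh^n$ is a noncommutative projective surface, and $C$ is its curve at infinity. We call $T$ *trivial* if $T\cong B[h]$, that is, if the surface is a cone.

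The Weyl algebra is a filtered deformation with $C=\mathbb P^1$, $d=1$ and $\sigma=1$. When $C$ has genus one and $\sigma$ has infinite order, $T$ is called an *elliptic algebra* of degree $d$.

**Theorem A.** *Let $A$ be a filtered deformation of $B(C,\mathfrak d,\sigma)$, with quotient division ring $D$.*

1. *If $C=\mathbb P^1$, then $D$ is the quotient ring of the Weyl algebra or of $k\langle x,y\rangle/(xy-qyx)$ for some $q\in k^\times$.*
2. *If $C$ has positive genus and $\sigma$ has finite order, then $A$ is a finite module over its centre.*
3. *In the remaining case, $D$ is either $K(z;\sigma)$ or $D(S)$ for a Sklyanin algebra $S$.*

**Corollary.** *Artin's conjecture holds for every connected graded domain $R$ having a homogeneous normal element $g$ of positive degree such that $R/gR$ is a twisted homogeneous coordinate ring of a smooth curve.*

In case 3 we determine the algebra itself. A Sklyanin algebra $S$ has a central cubic element $g$, and $S_3/kg$ is the space of sections of a line bundle of degree 9 on an elliptic curve. For an effective divisor $\mathfrak e$, Rogalski's blowup $S(\mathfrak e)$ is the subalgebra of the Veronese ring $S^{(3)}$ generated by the elements of $S_3$ that vanish on $\mathfrak e$ [Ro].

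**Theorem B.** *Let $T$ be a nontrivial elliptic algebra of degree $d$. Then $d\le9$, and $D(T)\cong D(S)$ for a Sklyanin algebra $S$ attached to $C$ and a translation $\rho$ with $\rho^3=\sigma$. Moreover:*

- *if $d=9$, then $T\cong S^{(3)}$;*
- *if $2\le d\le7$, then $T\cong S(\mathfrak e)$ with $\deg\mathfrak e=9-d$;*
- *if $d=1$, then $T$ embeds birationally in $S^{(3)}$, with $h\mapsto g$;*
- *if $d=8$, then every one-point blowup of $T$ has the form $S(\mathfrak e)$ with $\deg\mathfrak e=2$.*

We do not prove the full conjecture. Singular curves at infinity, and surfaces not known to have a normal element, are not covered.

### Previous work

Artin and Stafford [AS] proved the analogue of the conjecture for curves. For surfaces it has been verified for explicit families, such as quadrics [PV] and the algebras of three-periodic elliptic helices [CN]. It is also known for affine surfaces with a locally nilpotent derivation [BS].

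Elliptic algebras are the setting of the birational theory of Rogalski, Sierra and Stafford [RSS1–3]. Their recognition theorem [RSS3] identifies a *smooth* elliptic algebra of degree 7 with some $S(\mathfrak e)$, *provided* it has three line modules with prescribed intersections. Theorem B needs neither hypothesis.

Rains [Ra] studied filtered deformations of elliptic twisted coordinate rings, also allowing vector bundles. He proved that the centre deforms when the translation is torsion, and computed the deformations in many cases. He constructed families from noncommutative del Pezzo surfaces and conjectured that they are exhaustive. Theorem B gives such an exhaustiveness statement in rank one, for every translation of infinite order.

### Method

We reduce modulo primes at which $\sigma$ has order a power of 2. The algebra becomes an order on a commutative del Pezzo surface or on a cone. In the first case, the classical map from the resolved surface to $\mathbb P^2$ gives a chain of right ideals whose homomorphisms form a Sklyanin algebra. The degrees in this construction do not depend on the prime, so the conclusion returns to characteristic zero.

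Studying the conjecture through orders is Artin's idea [Ar1]; see also [CK]. Recovering a Sklyanin algebra from a sequence of modules goes back to Bondal and Polishchuk [BP] and is used in [RSS3]. Section 3 adapts an argument of Rains [Ra], who credits Hayashi.

## 2. Conventions

The rings $B$, $A$ and $T$ are noetherian domains [AV]. The function $v=-\deg$ extends to a discrete valuation of $D=\operatorname{Frac}A=D(T)$, with associated graded ring $K[z^{\pm1};\sigma]$. If $v(u)\ge0$, we write $\bar u\in K$ for the residue of $u$.

We use the following facts from [ATV], over algebraically closed fields of characteristic not 2 or 3. Let $C$ have genus one, let $\mathfrak m$ be a divisor of degree 3, and let $\rho$ be a translation with $\rho^3\ne1$. The *Sklyanin algebra* $S=S(C,\mathfrak m,\rho)$ is generated by $H^0(\mathcal O(\mathfrak m))$, subject to the quadratic relations of $B(C,\mathfrak m,\rho)$. It is a noetherian domain with $\dim S_n=\binom{n+2}2$. It has a central element $g\in S_3$, unique up to a scalar, such that $S/gS=B(C,\mathfrak m,\rho)$.

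In Sections 3 and 4 the ground field is an algebraically closed field $\kappa$, possibly of positive characteristic.

## 3. The centre when $\sigma$ has finite order

Suppose that $C$ has positive genus and that $\sigma$ has finite order $N$, invertible in $\kappa$. Let $\pi:C\to E=C/\langle\sigma\rangle$ be the quotient map and put $\mathfrak n=\pi_*\mathfrak d$. Then $\mathfrak d_N=\pi^*\mathfrak n$, and
$$Z(B)=\bigoplus_m H^0(E,\mathcal O(m\mathfrak n))\,z^{Nm}.$$
The ring $B$ is a finite Cohen–Macaulay $Z(B)$-module of rank $N^2$.

**Lemma 3.1.** *A derivation $\partial$ of $B$ of degree $j$ that kills $Z(B)$ equals $\operatorname{ad}q$ for some $q\in B_j$.*

*Proof.* The ring $K[z^{\pm1};\sigma]$ is Azumaya over its centre, so $\partial=\operatorname{ad}q$ with $q\in Kz^j$. If $N\mid j$, the average of the conjugates of $q$ by powers of $z$ is central. In that case we subtract it from $q$.

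Fix $p\in C$, and let $\mathcal O$ be the semilocal ring of its orbit. A central localization of $B$ has the form $\mathcal O[u^{\pm1};\sigma]$ with $\deg u=1$. Write $q=fu^j$. It suffices to show that $f$ is regular at $p$.

Since $\partial u=(f-f^\sigma)u^{j+1}$, we have $f-f^\sigma\in\mathcal O$. Hence $f-f_0\in\mathcal O$, where $f_0$ is the $\sigma$-average of $f$. If $N\mid j$, then $f_0=0$ and we are done.

Otherwise, applying $\partial$ to $x\in\mathcal O$ shows that $f_0(x^{\sigma^j}-x)\in\mathcal O$. If $\sigma^jp\ne p$, we can choose $x$ so that $x^{\sigma^j}-x$ is a unit at $p$. If $\sigma^jp=p$, we can make it vanish to order exactly one, and $\operatorname{ord}_pf_0$ is divisible by the order of the stabilizer of $p$, which is at least 2. In both cases $f_0$ is regular at $p$. ∎

**Proposition 3.2.** *We have $\operatorname{gr}Z(A)=Z(B)$. Hence $A$ is a finite Cohen–Macaulay $Z(A)$-module of rank $N^2$.*

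*Proof.* Suppose that every homogeneous $c\in Z(B)$ has a homogeneous lift $\hat c\in T$ with $[\hat c,T]\subset h^mT$. This holds for $m=1$. Choose the lifts linearly in $c$.

The map $h^{-m}[\hat c,-]$ induces a derivation $\partial_c$ of $B$ of degree $\deg c-m$. The bracket $\{c,c'\}=\partial_c(c')$ on $Z(B)$ is alternating and is a derivation in $c'$. So it is a biderivation, of degree $-m$.

We claim that it vanishes. This is clear if $N\nmid m$. Otherwise, extend it to a rational bivector on the punctured spectrum of the commutative ring $B^{(N)}$. This space is a $\mathbb G_m$-torsor over $C$. The contraction of the bivector with $dc$ is the regular vector field $\partial_c$, and at each point some $dc$ is nonzero. So the bivector is regular. It is therefore a section of $T_C\otimes\mathcal O(\mathfrak d_{-m})$. This bundle has negative degree, which proves the claim.

By Lemma 3.1, $\partial_c=\operatorname{ad}q$ with $q\in B_{\deg c-m}$. Replacing $\hat c$ by $\hat c-h^m\hat q$, where $\hat q$ lifts $q$, takes us from $m$ to $m+1$. Once $m>\deg c$ we have $q=0$. So the lift of $c$ stabilizes at a central element. ∎

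This proves Theorem A(2).

## 4. Torsion translations

Consider the following property of $T$. It involves only elements of bounded degree.

> **($*$)** There exist an effective divisor $\mathfrak m$ of degree 3, a translation $\rho$ with $\rho^3=\sigma$, a graded homomorphism $\iota:T\to S^{(3)}$ where $S=S(C,\mathfrak m,\rho)$, and a nonzero $w\in S_{51}$, such that
> $$\iota(h)=g,\qquad \iota(T_1)\not\subset gS,\qquad S_3w\subset\iota(T_{18}).$$

**Theorem 4.1.** *Let $\kappa$ have characteristic $0$ or at least $11$. Let $C$ have genus one, and let $\sigma$ be a translation of finite order $N>1$, invertible in $\kappa$.*

1. *If the centre of $D$ is not a rational function field over $\kappa$, then $T$ is trivial.*
2. *If it is rational, then $d\le9$. If moreover $d\neq8$, then $(*)$ holds.*

The proof occupies the rest of this section. Note that $\pi:C\to E$ is now étale and $E$ has genus one.

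### 4.1. The order and its centre

Put $Z=Z(A)$, $Z^+=\bigoplus_m(Z\cap A_{Nm})s^m$ and $X=\operatorname{Proj}Z^+$. By Proposition 3.2, $Z^+/sZ^+$ is the section ring of $(E,\mathfrak n)$. That ring is normal and Gorenstein with $a$-invariant $0$. So $Z^+$ is normal and Gorenstein with $a$-invariant $-1$.

Thus $X$ is a normal surface containing $E$ as an ample Cartier divisor. It is smooth along $E$, and
$$X\setminus E=\operatorname{Spec}Z,\qquad\omega_X=\mathcal O(-E),\qquad E^2=d.$$
Let $\mu:Y\to X$ be the minimal resolution. Hidaka and Watanabe [HW] classified normal Gorenstein surfaces with ample anticanonical divisor, in every characteristic. There are two possibilities.

- **Cone case.** $Y$ is a $\mathbb P^1$-bundle over an elliptic curve, and $\mu$ contracts a section $E_0$.
- **Rational case.** $X$ has only rational double points and $Y$ is a weak del Pezzo surface. Then $d\le9$. For $d\neq8$ there is a birational morphism $Y\to\mathbb P^2$.

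Let $\mathcal A(n)$ be the coherent sheaf on $X$ associated with $\bigoplus_mA_{n+Nm}s^m$, regarded as a subsheaf of $D$. Then $\mathcal A=\mathcal A(0)$ is an order and $H^0(\mathcal A(n))=A_n$. We have $\mathcal A(n+N)=\mathcal A(n)\otimes\mathcal O(E)$, and there are exact sequences
$$0\to\mathcal A(n-1)\to\mathcal A(n)\to\pi_*\mathcal O_C(\mathfrak d_n)\to0.$$
These remain exact on global sections, and $H^1(\mathcal O_C(\mathfrak d_n))=0$ for $n>0$. Descending induction from Serre vanishing shows that $\mathcal A(n)$ has no higher cohomology for $n\ge0$. Hence
$$\chi(\mathcal A(n))=1+\tfrac12dn(n+1)\qquad(n\ge0).\tag{1}$$

**Lemma 4.2.** *Let $y\in E$, and let $\varpi$ be a local equation of $E$. The completion $\hat{\mathcal A}_y$ is the algebra of matrices in $M_N(\hat{\mathcal O}_{X,y})$ that are upper triangular modulo $\varpi$. The ideal $\mathcal A(-1)$ corresponds to the matrices that are strictly upper triangular modulo $\varpi$, and the $\mathcal A(n)$ are its powers. On the smooth locus of $X\setminus E$, the order $\mathcal A$ is Azumaya.*

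*Proof.* The ideal $J=\mathcal A(-1)_y$ lies in the radical of $\mathcal A_y$. Lift a generator of $\pi_*\mathcal O_C(\mathfrak d_{-1})_y$ to $t\in J$, and lift its inverse to $\mathcal A(1)_y$. The product of these lifts is a unit. Hence $\mathcal A(n)_y=t^{-n}\mathcal A_y=\mathcal A_yt^{-n}$.

Now complete. The quotient by $J$ is a product of $N$ copies of $\hat{\mathcal O}_{E,y}$, permuted cyclically by conjugation by $t$. Lift the primitive idempotents to orthogonal idempotents $e_i$, $i\in\mathbb Z/N$. With suitable numbering, $e_i(J^r/J^{r+1})e_j$ is $\hat{\mathcal O}_{E,y}$ if $j-i\equiv r$, and zero otherwise.

Since $J^N=(\varpi)$, Nakayama's lemma shows that each $e_i\hat{\mathcal A}_ye_j$ is free of rank one. Choose generators $x_i$ of $e_i\hat{\mathcal A}_ye_{i+1}$. A product of $r<N$ consecutive $x_i$ generates the corresponding component, and a product of $N$ of them is a unit times $\varpi e_i$. This is the stated matrix description.

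Consequently the non-Azumaya locus in $X\setminus E$ is closed in $X$. It is finite because $E$ is ample. On the smooth locus $\mathcal A$ is locally free, so the non-Azumaya locus there is the zero set of the determinant of $\mathcal A\otimes\mathcal A^{\rm op}\to\mathcal End(\mathcal A)$. Being finite, it is empty. ∎

Call a curve $\Gamma\subset Y$ *totally ramified* if $v_\Gamma=\operatorname{ord}_\Gamma\circ\operatorname{Nrd}$ is a valuation of $D$ whose residue ring is a field of degree $N$ over $\kappa(\Gamma)$. In that case, if $v_\Gamma(a)=0$, then $\operatorname{Nrd}(a)|_\Gamma$ is the norm of the residue of $a$. The curve $E$ is totally ramified, and $v_E=v$.

**Lemma 4.3.** *Let $\Gamma$ be a totally ramified smooth curve of genus one. Let $W\subset D$ be a finite-dimensional subspace such that $v_\Gamma$ is constant on $W\setminus0$. Suppose that the function $\operatorname{Nrd}(ab^{-1})|_\Gamma$ has degree at most $m$ for all nonzero $a,b\in W$. Then $\dim W\le\max(m,1)$.*

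*Proof.* Divide by one nonzero element of $W$ and take residues. This embeds $W$ in the function field of a smooth curve $\Gamma'$ covering $\Gamma$. Let $m'$ be the degree of the line bundle that $W$ generates.

The resulting linear system has no base points, so it has two members with disjoint images in $\Gamma$. The norm of the ratio of the corresponding sections has degree $m'$. Thus $m'\le m$. Since $\Gamma'$ has positive genus, $\dim W\le\max(m',1)$. ∎

### 4.2. The cone case

Adjunction along $E_0$ gives $K_Y=-E-E_0$. So $E$ is a section disjoint from $E_0$, and $Z$ is the section ring of a line bundle of degree $d$ on $E_0$. For nonzero $c\in Z$, the lowest and highest degrees of its homogeneous components are $\operatorname{ord}_{E_0}c$ and $-\operatorname{ord}_Ec$.

On the generic fibre of the ruling, the Brauer class of $D$ is unramified away from the two rational points $E$ and $E_0$. Its residue at $E$ has order $N$. By Faddeev's reciprocity law [GS, §6.4], the two residues sum to zero. So the residue at $E_0$ also has order $N$, and $E_0$ is totally ramified. Put $v_0=v_{E_0}$. Since $\operatorname{Nrd}(A)\subset Z$,
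$$0\le v_0(a)\le\deg a\qquad(0\ne a\in A).\tag{2}$$

Let $F^j=\{a\in A:v_0(a)\ge j\}$. If $v_0(a)=j$, the lowest component of $\operatorname{Nrd}(a)$ is a section of a line bundle of degree $jd$. Lemma 4.3 therefore gives
$$\dim F^j/F^{j+1}\le\max(jd,1)=\dim B_j.$$
Hence $\dim A/F^n\le\dim A_{n-1}$, and so $\dim(A_n\cap F^n)\ge\dim B_n$.

By (2), $A_{n-1}\cap F^n=0$. It follows that $A_n=A_{n-1}\oplus(A_n\cap F^n)$. The spaces $A_n\cap F^n$ thus form a grading of the algebra $A$ that splits its filtration. This proves Theorem 4.1(1).

### 4.3. Resolving the order

From now on we are in the rational case, with $d\ne8$.

**Lemma 4.4.** *The restriction of $\mathcal A$ to the smooth locus of $X$ extends to an order $\mathcal A_Y$ on $Y$ that is Azumaya off $E$ and satisfies $R\mu_*\mathcal A_Y=\mathcal A$.*

*Proof.* Let $y$ be a singular point of $X$. Its Dynkin diagram has at most 8 vertices. By our assumption on the characteristic, $\hat{\mathcal O}_{X,y}=\kappa[[x_1,x_2]]^G$ for a finite group $G\subset SL_2(\kappa)$ of invertible order [Ar2].

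The punctured spectrum of $\kappa[[x_1,x_2]]$ has trivial Picard and Brauer groups. By the Hochschild–Serre spectral sequence, the Brauer group of the punctured spectrum of $\hat{\mathcal O}_{X,y}$ is
$$H^2(G,\kappa[[x_1,x_2]]^\times)=H^2(G,\kappa^\times).$$
This vanishes, because the Sylow subgroups of $G$ are cyclic or generalized quaternion. Since $\hat{\mathcal A}_y$ is reflexive, it equals $\operatorname{End}(P)$ for a reflexive module $P$.

By [AVe, Es], the sheaf $\tilde P=\mu^*P/\text{torsion}$ is locally free and generated by global sections, with $\mu_*\tilde P=P$ and $R^1\mu_*\tilde P^\vee=0$. So $\mu_*\mathcal End(\tilde P)=\operatorname{End}(P)$. Also $\mathcal End(\tilde P)$ is a quotient of a sum of copies of $\tilde P^\vee$, so its $R^1\mu_*$ vanishes. Formal gluing of these Azumaya algebras to $\mathcal A$ gives $\mathcal A_Y$. ∎

We now work on $Y$. We write $\mathcal A$ for $\mathcal A_Y$, and $\mathcal A(n)$ for the corresponding invertible bimodules. Formula (1) and the equality $H^0(\mathcal A(n))=A_n$ still hold. For a right module $\mathcal F$, put $\mathcal F(n)=\mathcal F\otimes_{\mathcal A}\mathcal A(n)$.

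By Lemmas 4.2 and 4.4, the stalks of $\mathcal A$ have finite global dimension. The reduced trace identifies $\mathcal Hom(\mathcal A,\mathcal O_Y)$ with $\mathcal A(N-1)$, as one sees from the matrix description. Since $\omega_Y=\mathcal O(-E)$, the dualizing bimodule is $\mathcal A(-1)$. Serre duality for coherent right $\mathcal A$-modules therefore reads
$$\operatorname{Ext}^i(\mathcal F,\mathcal G)^*\cong\operatorname{Ext}^{2-i}(\mathcal G,\mathcal F(-1)).\tag{3}$$
Put $\chi(\mathcal F,\mathcal G)=\sum(-1)^i\dim\operatorname{Ext}^i(\mathcal F,\mathcal G)$.

Let $\mathcal I\subset\mathcal A$ be a nonzero right ideal. Then $\operatorname{End}\mathcal I$ is a finite-dimensional subalgebra of $D$, so it equals $\kappa$. As $\mathcal I(-1)$ is a proper submodule of $\mathcal I$, it follows that $\operatorname{Hom}(\mathcal I,\mathcal I(-1))=0$. By (3),
$$\chi(\mathcal I,\mathcal I)\le1.\tag{4}$$

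### 4.4. A chain of right ideals

Fix a birational morphism $Y\to\mathbb P^2$. It maps $E$ isomorphically onto a smooth cubic. Let $\ell\subset Y$ be the preimage of a general line. Then $\ell^2=1$, and $\ell$ meets $E$ transversally in three points.

By Tsen's theorem and Lemma 4.2, $\mathcal A|_\ell$ is a hereditary order in $M_N(\kappa(\ell))$. By a *lattice* we mean a nonzero coherent $\mathcal A|_\ell$-submodule $M$ of a fixed simple right $M_N(\kappa(\ell))$-module.

The quotient $M/M(-1)$ is a module over $\mathcal A/\mathcal A(-1)=\pi_*\mathcal O_C$. It is the structure sheaf of a divisor $\delta(M)$ on $C$, consisting of one point above each point of $\ell\cap E$.

At each point of $\ell$, the stalks of lattices form a chain. There are two kinds of step down such a chain.

- At a point of $\ell\cap E$, one step lowers $\chi(M)$ by 1. It moves the corresponding point of $\delta(M)$ by $\sigma^{\epsilon}$, for a fixed sign $\epsilon$.
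- At any other point, one step lowers $\chi(M)$ by $N$ and leaves $\delta(M)$ unchanged.

Let $\eta\in\operatorname{Pic}^0C$ be the class of $\sigma^\epsilon(p)-p$. It is independent of $p$ and has order $N$. We conclude that $\chi(M)$ takes every integer value, and that
$$\text{the class of }\delta(M)+\chi(M)\eta\text{ in }\operatorname{Pic}C\text{ is independent of }M.\tag{5}$$

For lattices $M$ and $M'$ we have
$$\chi(\mathcal A,M)=\chi(M),\qquad\chi(M,\mathcal A)=\chi(M)-3,\qquad\chi(M,M')=-1.\tag{6}$$
The second formula follows from (3). For the third, the derived restriction of $M$ to $\ell$ has homology $M$ in degree 0 and $M\otimes\mathcal O(-\ell)$ in degree 1. Both are locally projective over $\mathcal A|_\ell$, and $\mathcal H=\mathcal Hom_{\mathcal A}(M,M')$ is a line bundle on $\ell$. Hence $\chi(M,M')=\chi(\mathcal H)-\chi(\mathcal H\otimes\mathcal O(\ell))=-1$.

**Lemma 4.5.** *There are right ideals $\mathcal A=\mathcal I_0\supset\mathcal I_1\supset\cdots$ such that each $M_i=\mathcal I_i/\mathcal I_{i+1}$ is a lattice with $\chi(M_i)=1-i$, and $\chi(\mathcal I_i,\mathcal I_i)=1$.*

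*Proof.* We have $\chi(\mathcal A,\mathcal A)=1$ by (1). Suppose that $\mathcal I_i$ has been constructed. By (6), every lattice $M$ satisfies
$$\chi(\mathcal I_i,M)=\chi(M)+i,\qquad\chi(M,\mathcal I_i)=\chi(M)+i-3.\tag{7}$$
Choose $M$ with $\chi(M)=1-i$. By (3), $\operatorname{Ext}^2(\mathcal I_i,M)=0$, so there is a nonzero map $\mathcal I_i\to M$. Let $M_i$ be its image and $\mathcal I_{i+1}$ its kernel.

Then $M_i$ is a sublattice of $M$, so $r=\chi(M_i)+i$ is at most 1. By (6) and (7),
$$\chi(\mathcal I_{i+1},\mathcal I_{i+1})=1-r-(r-3)-1=3-2r.$$
Now (4) forces $r=1$. ∎

For $j\ge i$, put
$$U_{ij}=\operatorname{Hom}(\mathcal I_j,\mathcal I_i)=\{u\in D:u\mathcal I_j\subset\mathcal I_i\}.$$
Then $1\in U_{ij}$ and $U_{ij}U_{jl}\subset U_{il}$.

The ideal $\mathcal I_j$ has colength $j$ at the generic point of $\ell$, and equals $\mathcal A$ off $\ell$. So for $0\ne u\in U_{ij}$, the reduced norm has a pole of order at most $j-i$ along $\ell$ and no other pole. If $\lambda$ is the linear form defining our line, this says that
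$$\operatorname{Nrd}(u)=F_u/\lambda^{j-i}\quad\text{for a ternary form }F_u\text{ of degree }j-i.$$
The equation of the cubic divides $F_u$ exactly $v(u)$ times. In particular,
$$0\le3v(u)\le j-i.\tag{8}$$

**Lemma 4.6.** *We have $\dim U_{i,i+n}=\binom{n+2}2$. The residue map identifies $U_{i,i+1}$ with $H^0(\mathcal O_C(\delta_i))$, where $\delta_i=\delta(M_i)$.*

*Proof.* By (3), $\operatorname{Ext}^2(\mathcal I_{i+n},\mathcal I_i)$ is dual to a subspace of $\operatorname{Hom}(\mathcal I_i,\mathcal I_i(-1))=0$. So (7) gives
$$\dim U_{i,i+n}\ge\chi(\mathcal I_{i+n},\mathcal I_i)=1+\sum_{m=0}^{n-1}(m+2)=\binom{n+2}2.$$
For the reverse inequality, filter $U_{i,i+n}$ by $v$. If $v(u)=r$, then $F_u$ is the $r$th power of the cubic times a form of degree $n-3r$. By Lemma 4.3, the $r$th graded piece has dimension at most $\max(3(n-3r),1)$. These numbers sum to $\binom{n+2}2$ over $0\le r\le n/3$.

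The maps $M_i(-1)\to M_i$ are injective. So the sequences $0\to\mathcal I_{i+1}\to\mathcal I_i\to M_i\to0$ remain exact modulo $\mathcal A(-1)$. Hence
$$\mathcal I_i/\mathcal I_i(-1)=\mathcal O_C(-\delta_0-\dots-\delta_{i-1}).$$
Taking residues therefore maps $U_{i,i+1}$ into $H^0(\mathcal O_C(\delta_i))$. This map is injective by (8), and both spaces have dimension 3. ∎

### 4.5. The Sklyanin algebra

By (5), $\delta_i\sim\delta_0+i\eta$. Put $\mathfrak m=\delta_0$, and choose a translation $\rho$ with $\rho^*\mathfrak m\sim\mathfrak m+\eta$. Then $\rho^{i*}\mathfrak m\sim\delta_i$ for all $i$. Also $\rho^3\neq1$, because $\eta\ne0$. Let $S=S(C,\mathfrak m,\rho)$.

By Lemma 4.6 there are $f_i\in K^\times$ and isomorphisms $\varphi_i:S_1\to U_{i,i+1}$ such that $\varphi_i(x)$ has residue $f_ix^{\rho^i}$. Extend $\varphi_i$ to tensors by
$$\varphi_i(x_1\otimes\dots\otimes x_n)=\varphi_i(x_1)\varphi_{i+1}(x_2)\cdots\varphi_{i+n-1}(x_n)\in U_{i,i+n}.$$
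For a homogeneous tensor $a$, the residue of $\varphi_i(a)$ vanishes exactly when $a$ maps to zero in $B(C,\mathfrak m,\rho)$.

By (8), the residue map is injective on $U_{i,i+2}$. So every $\varphi_i$ kills the relations of $S$. We obtain maps $\varphi_i:S_n\to U_{i,i+n}$ satisfying
$$\varphi_i(ab)=\varphi_i(a)\varphi_{i+\deg a}(b).$$
Since $g$ is central,
$$\varphi_i(x)\varphi_{i+1}(g)=\varphi_i(g)\varphi_{i+3}(x)\qquad(x\in S_1).\tag{9}$$

Thus either all the $\varphi_i(g)$ vanish or none does. Put $S'=S/gS$ in the first case and $S'=S$ in the second. Every nonzero homogeneous element of $S$ is a power of $g$ times an element outside $gS$. So in both cases each $\varphi_i$ is injective on each $S'_n$. By the Ore condition,
$$ab^{-1}\longmapsto\varphi_0(a)\varphi_0(b)^{-1}\tag{10}$$
is a well-defined embedding of division rings $D(S')\to D$.

**Lemma 4.7.** *The elements $\varphi_i(g)$ are nonzero.*

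*Proof.* Suppose that they vanish. Then the image of (10) is a subfield of $D$ that the residue map carries isomorphically onto $K$. This subfield contains $U_{01}$, because $1\in U_{01}$.

Choose a $3\times3$ array of points of $C$ in which every row and every column is a divisor linearly equivalent to $\delta_0$. The upper left $2\times2$ block can be chosen freely. For a general choice, the nine points have distinct images in $E$.

Let $u_1,u_2,u_3\in U_{01}$ correspond to the rows, and $u_1',u_2',u_3'\in U_{01}$ to the columns. The residues of $u_1u_2u_3$ and $u_1'u_2'u_3'$ have the same divisor. Both products lie in our subfield, so they are proportional. Taking reduced norms shows that $F_{u_1}F_{u_2}F_{u_3}$ and $F_{u_1'}F_{u_2'}F_{u_3'}$ are proportional.

By unique factorization, the linear form $F_{u_1}$ is proportional to some $F_{u_j'}$. These forms cut out on $E$ the images of the first row and of the $j$th column. Those images are different, a contradiction. ∎

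So $S'=S$. By Lemma 4.6, each $\varphi_i:S_n\to U_{i,i+n}$ is bijective. By (8), $v(\varphi_i(g))=1$.

For nonzero $x,x'\in S_1$, equation (9) shows that $\varphi_0(g)$ conjugates $\varphi_3(x)\varphi_3(x')^{-1}$ to $\varphi_0(x)\varphi_0(x')^{-1}$. Conjugation by an element of value 1 acts on $K$ as $\sigma^{-1}$. Hence $(x/x')^{\rho^3}=(x/x')^\sigma$, and so $\rho^3=\sigma$.

We now construct $\iota$. Put $\gamma_n=\varphi_0(g^n)$. It lies in $U_{0,3n}$ and has value $n$, so $\gamma_n\mathcal I_{3n}\subset\mathcal A(-n)$. For $a\in A_n=H^0(\mathcal A(n))$ we therefore have $a\gamma_n\in U_{0,3n}$. Define $\iota(ah^n)\in S_{3n}$ by
$$\varphi_0(\iota(ah^n))=a\gamma_n.$$
Equivalently, (10) sends $\iota(ah^n)g^{-n}$ to $a$. So $\iota$ is a graded homomorphism with $\iota(h)=g$. If $\deg a=1$, then $v(a\gamma_1)=0$, and so $\iota(ah)\notin gS$.

It remains to find $w$. We have $\chi(M_i(n))=1-i+3n$, so (1) gives
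$$\chi(\mathcal I_3(18))=1+171d-162>0.$$
By (3), $H^2(\mathcal I_3(18))$ is dual to $\{u\in U_{03}:v(u)\ge19\}$, which is zero by (8). So $\mathcal I_3(18)$ has a nonzero section $a$.

Then $a\gamma_{18}\in U_{3,54}$, so $a\gamma_{18}=\varphi_3(w)$ for some nonzero $w\in S_{51}$. For $x\in S_3$ we have $\varphi_0(x)a\in A_{18}$ and $\varphi_0(x)a\gamma_{18}=\varphi_0(xw)$. Thus $xw\in\iota(T_{18})$. This proves $(*)$ and completes the proof of Theorem 4.1. ∎

## 5. Proof of Theorem B

Let $T$ be an elliptic algebra over $k$. After choosing an origin on $C$, the automorphism $\sigma$ is translation by a point $P$ of infinite order.

**Spreading out.** Choose a finitely generated subring $\Lambda\subset k$ over which $C$, $P$ and $\mathcal O(\mathfrak d)$ are defined, with $C$ smooth. The twisted coordinate ring $B_\Lambda$ has projective graded pieces, and its formation commutes with base change. It is noetherian by Keeler's theorem on twisted coordinate rings over a noetherian base [Ke]. Hence it is finitely presented.

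Lift its homogeneous generators to $A$. Each defining relation, evaluated on these lifts, is a $k$-linear combination of words of smaller weight. Enlarge $\Lambda$ to contain the finitely many coefficients that occur.

Let $A_\Lambda$ be the $\Lambda$-algebra generated by the lifts, filtered by weight. Then $\operatorname{gr}A_\Lambda$ is a quotient of $B_\Lambda$ through which the injection $B_\Lambda\to B$ factors. So $\operatorname{gr}A_\Lambda=B_\Lambda$. Consequently the Rees algebra $T_\Lambda$ is finitely presented. Each geometric fibre $T_s$, for $s\in\operatorname{Spec}\Lambda$, is the Rees algebra of a filtered deformation of $B_s$.

**Choosing primes.** Localize $\Lambda$ so that $2,3,5,7$ are invertible and $P$ is disjoint from the zero section. Let $\Sigma$ be the set of closed points at which the order of $P$ is a power of 2. Theorem 4.1 applies to $T_s$ for every $s\in\Sigma$.

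We claim that $\Sigma$ is Zariski dense. By Lang's form of Siegel's theorem [La], an affine curve of genus one has only finitely many points over a finitely generated domain of characteristic zero. So over any nonempty affine open subset of $\operatorname{Spec}\Lambda$, the distinct sections $2^jP$ cannot all avoid the zero section. This proves the claim.

**Returning to characteristic zero.** The fibre $T_s$ is trivial exactly when the generators of $B_s$ have homogeneous lifts to $T_s$ that satisfy the relations of $B_s$. This asks for a solution of finitely many polynomial equations.

Property $(*)$ is also a condition of finite type. The pair $(\mathfrak m,\rho)$ varies in a scheme of finite type over $\Lambda$. The map $\iota$ is given by the images of finitely many generators, subject to finitely many relations. The other requirements are linear algebra in bounded degree.

By Chevalley's theorem, each of these two properties holds on a constructible subset of $\operatorname{Spec}\Lambda$. If such a subset is dense, it contains the generic point, and the property then holds for $T$.

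Now assume that $T$ is nontrivial. Then $T_s$ is nontrivial on a dense open set. By Theorem 4.1(1), the centre of $D(T_s)$ is rational for a dense set of $s\in\Sigma$. By Theorem 4.1(2), $d\le9$, and $T$ satisfies $(*)$ if $d\ne8$.

**The case $d\ne8$.** The map $\bar\iota:B\to S/gS$ induced by $\iota$ is nonzero in degree one. Its target is a domain, so its image is infinite-dimensional. Because $\sigma$ has no finite orbit, every nonzero graded ideal of $B$ has finite codimension [AS, §4]. So $\bar\iota$ is injective, and therefore so is $\iota$.

The elements $xg^{-1}$ with $x\in S_3$ generate $D(S)$. Each of them equals $(xw)(gw)^{-1}$, a ratio of elements of $\iota(T_{18})$. Hence $D(T)=D(S)$. Since $\bar\iota$ is injective, the $h$-adic and $g$-adic valuations agree. So $\bar\iota$ induces an isomorphism of the function fields of the two curves.

Let $d\ge2$. Then $|\mathfrak d|$ has no base points. So $\bar\iota(B_1)$ is a complete linear system of degree $d$ inside the complete system $S_3/kg$ of degree 9. It therefore consists of the sections vanishing on an effective divisor $\mathfrak e$ of degree $9-d$. The ring $B$, and hence $T$, is generated in degree one [Ro, Lemma 3.1]. Thus $\iota(T)=S(\mathfrak e)$. For $d=9$ this is $S^{(3)}$.

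**The case $d=8$.** A one-point blowup $T'\subset T$ is an elliptic algebra with $T'/hT'=B(C,\mathfrak d-p,\sigma)$ and $D(T')=D(T)$ [RSS1, RSS3].

Suppose that $T'$ is trivial. Spread out its splitting, its inclusion in $T$, and expressions for the generators of $T$ as fractions over $T'$. For every $s\in\Sigma$ in some dense open set, we then have $D(T_s)=\kappa(C_s)(z;\sigma)$. The centre of this division ring is $\kappa(C_s/\langle\sigma\rangle)(z^N)$, which is not rational. This contradicts what we proved above.

So $T'$ is nontrivial, and the case $d=7$ applies to it. This completes the proof of Theorem B. ∎

An automorphism of infinite order of a curve of positive genus is a translation of a curve of genus one. If $T$ is trivial, then $D=K(z;\sigma)$. So Theorem A(3) follows from Theorem B.

## 6. The rational curve and the Corollary

For $C=\mathbb P^1$ we lower the degree using Rogalski's blowup construction [Ro].

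**Lemma 6.1.** *Let $C=\mathbb P^1$, $d\ge2$ and $p\in C$. Then $A$ contains a filtered deformation of $B'=B(C,\mathfrak d-p,\sigma)$ with the same quotient ring.*

*Proof.* Let $\bar I\subset B$ be the right ideal of sections vanishing at $p$, and let $I\subset T$ be its preimage. Put $Q=T/I$ and $V=I_1$. There is an exact sequence of graded $B$-modules
$$0\to hT/hI\to I/hI\to\bar I\to0,\qquad hT/hI\cong Q(-1).$$
Under the equivalence $\operatorname{qgr}B\simeq\operatorname{coh}C$ of [AV], the module $\bar I$ becomes a line bundle and $Q(-1)$ becomes a sheaf of length one. So the sequence splits in $\operatorname{qgr}B$.

This gives a graded map $\psi$ from $I/hI$ to the saturation of $Q(-1)$, injective on $hT/hI$. The saturation is one-dimensional in each degree. Hence $\psi(V)=k\psi(h)$, and the annihilator of $\psi(h)$ in $T_1$ is $V$.

Suppose that $\sum a_ib_i=hc$ with $a_i,b_i\in V$ and $c\in T_1$. Applying $\psi$ gives $\psi(h)c=0$, so $c\in V$. Thus, for $T'=k\langle V\rangle$, the ring $T'/hT'$ satisfies all the quadratic relations of $B'$. The ring $B'$ is quadratic, being a twist of a Veronese subring of $k[x,y]$. Therefore $T'/hT'=B'$.

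Write $T_1=V\oplus ke$. Choose $b\in V$ whose image in $B_1$ is nonzero and vanishes on $p+\sigma(p)$. The image of $eb$ then lies in $B_2'$. Hence $e(b-\alpha h)\in T'_2$ for some $\alpha\in k$. So $e$ is a fraction over $T'$, and $D(T')=D(T)$. ∎

*Proof of Theorem A(1).* By Lemma 6.1 we may assume that $d=1$. Choose a coordinate $\xi$ with $\xi^\sigma=q\xi+c$, and take $\mathfrak d=\infty$. Then $B$ is generated by $x=z$ and $y=\xi z$, with the single relation $xy=qyx+cx^2$. Adding lower terms, the relation of $A$ can be written
$$yx=\tau(x)y+f(x),$$
where $\tau$ is an affine automorphism of $k[x]$ and $f\in k[x]$.

If $\tau\ne1$, put $y'=y+f/(\tau(x)-x)$. Then $y'x=\tau(x)y'$, so $D=k(x)(y';\tau)$. This is the quotient ring of a quantum plane if $\tau$ has a fixed point in $\mathbb A^1$. It is the quotient ring of the Weyl algebra if $\tau$ is a translation.

If $\tau=1$, then either $f=0$ and $D=k(x,y)$, or $[f^{-1}y,x]=1$ and $D$ is the quotient ring of the Weyl algebra. ∎

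*Proof of the Corollary.* Let $m=\deg g$ and $R/gR=B(C,\mathfrak d,\sigma)$. Filter $A=R[g^{-1}]_0$ by $A_n=R_{mn}g^{-n}$. Its quotient ring is $D(R)$.

Its associated graded ring is the twist of $B(C,\mathfrak d_m,\sigma^m)$ by the graded automorphism induced by $x\mapsto g^{-1}xg$. That automorphism comes from an automorphism $\theta$ of $C$ that commutes with $\sigma$ and preserves the class of $\mathfrak d$. The twist is therefore $B(C,\mathfrak d_m,\theta\sigma^m)$. So Theorem A applies, and every division ring it lists is on Artin's list. ∎
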